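\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\bZ{{\mathbb Z}}
\def\bR{{\mathbb R}}
\def\El{\mathcal L}
\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Der{\operatorname{Der}}
\newcommand\Ker{\operatorname{Ker}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\ad{\operatorname{ad}}
\newcommand\tr{\operatorname{tr}}
\newcommand\dv{\operatorname{div}}
\newcommand\res{\operatorname{res}}
\newcommand\vol{\operatorname{vol}}

\begin{document}

\title[Lifts of primitive systems]
{Lifts of primitive systems from free nilpotent groups to free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

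\begin{abstract}
We prove that all primitive systems of $m$ elements in the free nilpotent group of rank $n\geq 2$ and class $c$ lift to primitive systems in the free group if and only if $c\leq\max\{2,2(n-m)\}$. This completes the solution of a lifting problem studied by Gupta-Gupta. In particular, in every rank $n\geq 2$ there is a single primitive element of class $2n-1$ which does not lift. The lifts are constructed using the Johnson homomorphisms, and the obstruction is a residue modulo $5$ of invariant differential forms on products of rotation groups. A similar residue exists for each prime $p\geq 5$ and shows that the primitive elements of the free group are not dense among those of its pro-$p$ completion.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be the free group with basis $\mb x_1,\ldots,\mb x_n$, for $n\geq 2$, and let $N_c$ be its largest nilpotent quotient of class $c$. A \emph{primitive system} in either group is a tuple $(\mb u_1,\ldots,\mb u_m)$ which can be completed to a basis, i.e., the image of $(\mb x_1,\ldots,\mb x_m)$ under an automorphism. For $m=1$, one speaks of a \emph{primitive element}. Each primitive system in $F$ projects to one in $N_c$, and a system in $N_c$ which arises in this way is said to \emph{lift}.

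For $m=n$, asking whether all systems lift amounts to asking whether $\Aut(F)\to\Aut(N_c)$ is onto. Andreadakis \cite{Andreadakis} and Bachmuth \cite{Bachmuth} showed that this holds only for $c\leq 2$. Bryant-Gupta-Levin-Mochizuki \cite{BGLM} later derived a general obstruction from the trace of the Fox Jacobian. Related traces were introduced by Morita \cite{Morita} and Satoh \cite{Satoh} in the study of the Johnson homomorphisms, and Darn\'e \cite{Darne} proved that the trace determines the image of these homomorphisms when the rank is large compared to the degree. See \cite{Kuno} for a recent survey.

For $m<n$, the remaining $n-m$ basis elements may be chosen freely, and one may hope to use them to cancel the trace. Gupta-Gupta \cite{GG} showed that this succeeds for free \emph{metabelian} nilpotent groups of every class provided $m\leq n-2$, and that it fails for $m=n-1$ and $c\geq 3$; see also \cite{GGR}. For $N_c$ itself, they obtained lifts in the range $c\leq n-m+1$.

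Their work left the question of how far this range extends. To our knowledge, it was not known for any $n\geq 3$ whether a single primitive element can ever fail to lift. Here we determine the exact range:

\begin{theorem}\label{main}
Let $n\geq 2$ and $1\leq m\leq n$. Every primitive system of $m$ elements in $N_c$ lifts to $F$ if and only if
\[
c\leq\max\{2,\,2(n-m)\}.
\]
\end{theorem}

For example, every primitive element of class at most four lifts in rank three, but
\[
[\mb x_2,[\mb x_2,[\mb x_3,[\mb x_3,\mb x_1]]]]\,\mb x_1\in N_5
\]
does not. Our arguments give some further information:

\vskip .15in

\noindent Theorem~\ref{thm:modp} provides, for each prime $p\geq 5$ and each $m<n$, an explicit system whose failure to lift is visible in a finite $p$-group;

\vskip .1in

\noindent Corollary~\ref{cor:nielsen} restates this in terms of Nielsen equivalence of generating tuples;

\vskip .1in

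\noindent and Corollary~\ref{cor:dense} shows that the primitive elements of $F$ are not dense among those of its profinite completion, or of its pro-$p$ completion for $p\geq 5$.

\vskip .15in

The lifts are produced by a short induction in the Lie ring of derivations of the free Lie ring. The main work lies in the obstruction (Section~\ref{sect:residue}), which starts from the following observation. A vector field on $\bR^3$ that commutes with rotations and is homogeneous of degree $p-2$ is a multiple of $|Y|^{p-3}Y$, and the divergence of this field is $p|Y|^{p-3}$. From this we obtain a residue, with values in $\bZ/p$, on rotation invariant top-degree forms near the identity of $SO(3)^{n-m}$. It depends only on a finite jet, and yet it satisfies Stokes' theorem.

It is instructive to compare this with the trace method of \cite{BGLM,Morita,Satoh}. That method examines the leading term of an automorphism which is close to the identity on \emph{all} generators. In our problem, nothing is known about the images of the last $n-m$ generators, so an argument about leading terms does not suffice. We instead show that the residue of the Jacobian of an \emph{arbitrary} endomorphism of a free group is determined by its action on homology (Proposition~\ref{prop:degree}). This is a local analogue modulo $p$ of the Gerstenhaber-Rothaus formula \cite{GR} for the degree of a word map on a compact Lie group, and its proof uses the Polyakov-Wiegmann identity \cite{PW}. The exponent $p-3$ is also the top degree of the symmetric algebra of the three-dimensional object of the Verlinde category, cf.\ \cite{EOV}, though we shall not need this fact.

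Our obstructions are all torsion. We do not know whether the primitive elements of $F$ are Zariski dense in the Malcev completion of every $N_c$ when $n\geq 3$, and we do not treat the pro-$2$ and pro-$3$ completions.

The plan of the paper is the following. Section~\ref{sect:notation} fixes notation for nilpotent quotients, Johnson homomorphisms, and the Magnus expansion. Section~\ref{sect:lifts} constructs the lifts. In Section~\ref{sect:residue}, we define the residue and study its behavior under word maps, and in Section~\ref{sect:obstruction}, we use it to finish the proof of Theorem~\ref{main}. Section~\ref{sect:examples} works out both sides of the threshold in rank three.

\section{Nilpotent quotients and Johnson homomorphisms}
\label{sect:notation}

We first fix our conventions. Group commutators are $[\mb a,\mb b]=\mb a\mb b\mb a^{-1}\mb b^{-1}$. The lower central series is indexed by $\Gamma_1=F$ and $\Gamma_{k+1}=[F,\Gamma_k]$, so that $N_c=F/\Gamma_{c+1}$. Group elements are written in boldface, and $x_i$ denotes the class of $\mb x_i$ in $H=N_1\cong\bZ^n$. Given $m$, we set
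\[
r=n-m,\qquad \mb y_j=\mb x_{m+j},\qquad y_j=x_{m+j},\qquad\text{for } 1\leq j\leq r.
\]
A subset of $N_c$ which generates $H$ also generates $N_c$, and $N_c$ is Hopfian. Thus, a tuple in $N_c$ is primitive if and only if its image in $H$ is primitive.

Let $\El=\bigoplus_{k\geq 1}\El_k$ be the free Lie ring over $\bZ$ on the letters $x_1,\ldots,x_n$. By the theorem of Magnus and Witt, $\Gamma_k/\Gamma_{k+1}\cong\El_k$, cf.\ \cite{MKS}. For $f\in\El$, let $f\partial_i$ be the derivation of $\El$ which sends $x_i$ to $f$ and the other letters to zero. The derivations of degree $k$ form the group
\[
\Der_k=\bigoplus_{i=1}^n\El_{k+1}\,\partial_i .
\]

For $k\geq 1$, put $\mc A_k=\Ker(\Aut(F)\to\Aut(N_k))$. The $k$th \emph{Johnson homomorphism} is
\[
\tau_k:\mc A_k\to\Der_k,\qquad \tau_k(\alpha)(x_i)=\alpha(\mb x_i)\mb x_i^{-1}\bmod\Gamma_{k+2}.
\]
It is standard \cite{Andreadakis,Darne,Kuno} that $[\mc A_k,\mc A_l]\subset\mc A_{k+l}$ and that $\tau_{k+l}([\alpha,\beta])=[\tau_k(\alpha),\tau_l(\beta)]$. Writing $\mc T_k$ for the image of $\tau_k$, we therefore have $[\mc T_k,\mc T_l]\subset\mc T_{k+l}$.

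If a Lie monomial $f\in\El_{k+1}$ does not involve $x_i$, and $\mb f$ is the corresponding group commutator, then the automorphism $\mb x_i\mapsto\mb f\mb x_i$ fixing the other generators shows that
\begin{equation}\label{eq:elementary}
f\partial_i\in\mc T_k .
\end{equation}
For $j\neq i$, the automorphism $\mb x_i\mapsto\mb x_j\mb x_i\mb x_j^{-1}$ likewise gives $[x_j,x_i]\partial_i\in\mc T_1$. Together these give
\begin{equation}\label{eq:degreeone}
\mc T_1=\Der_1 .
\end{equation}

\subsection{The Magnus expansion and Fox derivatives}

Let $\widehat T$ be the ring of formal power series over $\bZ$ in the non-commuting variables $x_1,\ldots,x_n$, which contains $\El$. The Magnus expansion is the ring homomorphism $\theta:\bZ[F]\to\widehat T$ with $\theta(\mb x_i)=1+x_i$. If $\mb f\in\Gamma_k$ has class $f\in\El_k$, then $\theta(\mb f)$ equals $1+f$ plus terms of degree greater than $k$.

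The Fox derivatives \cite{Fox} of $\mb u\in F$ and the formal derivatives of $a\in\widehat T$ are characterized by
\[
\mb u-1=\sum_j\frac{\partial\mb u}{\partial\mb x_j}(\mb x_j-1)
\qquad\text{and}\qquad
a-a(0)=\sum_j\frac{\partial a}{\partial x_j}\,x_j,
\]
and hence
\begin{equation}\label{eq:fox}
\theta\Big(\frac{\partial\mb u}{\partial\mb x_j}\Big)=\frac{\partial\,\theta(\mb u)}{\partial x_j}.
\end{equation}

Fix a prime $p$. For integral power series $a$ and $b$, in commuting or non-commuting variables, we write $a\equiv_k b$ if their coefficients agree modulo $p$ in all degrees at most $k$. The same notation applies entrywise to matrices. The elements $\mb u$ with $\theta(\mb u)\equiv_c 1$ form a normal subgroup of $F$ containing $\Gamma_{c+1}$, which is a term of the Zassenhaus filtration, and we let $P_c$ denote the quotient. Thus, $P_c$ is a finite $p$-group and a quotient of $N_c$. Two elements $\mb u,\mb v\in F$ have the same image in $P_c$ if and only if $\theta(\mb u)\equiv_c\theta(\mb v)$.

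\section{Construction of lifts}
\label{sect:lifts}

Let $\mc S_k\subset\Der_k$ consist of the derivations which kill $x_1,\ldots,x_m$. Clearly $[\mc S_k,\mc S_l]\subset\mc S_{k+l}$.

\begin{lemma}\label{lem:span}
$\Der_k=\mc T_k+\mc S_k$, for $1\leq k\leq\max\{1,2r-1\}$.
\end{lemma}

\begin{proof}
The case $k=1$ is \eqref{eq:degreeone}, so let $2\leq k\leq 2r-1$ and assume the result for $k-1$. We must show that $f\partial_i\in\mc T_k+\mc S_k$ for each $i\leq m$ and each Lie monomial $f$ of degree $k+1$.

Let $D\in\mc S_1$ and $g\in\El_k$. Since $D$ also lies in $\mc T_1$, and $g\partial_i\in\mc T_{k-1}+\mc S_{k-1}$ by induction, we have $[D,g\partial_i]\in\mc T_k+\mc S_k$. This bracket agrees with $(Dg)\partial_i$ on $x_1,\ldots,x_m$, and so
\begin{equation}\label{eq:step}
(Dg)\partial_i\in\mc T_k+\mc S_k .
\end{equation}

By \eqref{eq:elementary}, we may assume that $f$ involves $x_i$. The letters $y_1,\ldots,y_r$ then occur in $f$ at most $k\leq 2r-1$ times in all, so there is some $j>m$ for which $x_j$ occurs at most once.

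If $x_j$ does not occur, choose in $f$ an innermost bracket $[a,b]$ of two letters, and let $g$ be the monomial obtained by replacing this one bracket with $x_j$. Then $f=Dg$ for $D=[a,b]\partial_j$, and \eqref{eq:step} applies.

If $x_j$ occurs once, then by the Jacobi identity, $f$ is an integral combination of monomials
\[
[a_1,[a_2,\ldots,[a_k,x_j]\ldots]]
\]
in which each $a_l$ is a letter other than $x_j$. Such a monomial equals $Dg$ for $g=[a_1,\ldots,[a_{k-1},x_j]\ldots]$ and $D=[a_k,x_j]\partial_j$, so \eqref{eq:step} again applies.
\end{proof}

\begin{proposition}\label{prop:lifts}
If $c\leq\max\{2,2r\}$, then every primitive system of $m$ elements in $N_c$ lifts.
\end{proposition}

\begin{proof}
Let $\mb u_1,\ldots,\mb u_m\in F$ represent the system. Since $\Aut(F)\to GL(n,\bZ)$ is onto, there is an automorphism $\alpha$ with $\alpha(\mb x_i)\equiv\mb u_i$ modulo $\Gamma_2$, for $i\leq m$.

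Suppose that these congruences hold modulo $\Gamma_{k+1}$, where $1\leq k\leq c-1$. Then $\alpha^{-1}(\mb u_i)=\mb f_i\mb x_i$ with $\mb f_i\in\Gamma_{k+1}$. By Lemma~\ref{lem:span}, there is some $\beta\in\mc A_k$ with $\beta(\mb x_i)\equiv\mb f_i\mb x_i$ modulo $\Gamma_{k+2}$ for all $i\leq m$. Thus, $\alpha\beta(\mb x_i)\equiv\mb u_i$ modulo $\Gamma_{k+2}$, and the result follows by induction on $k$.
\end{proof}

\section{Residues of invariant forms and word maps}
\label{sect:residue}

The argument of Lemma~\ref{lem:span} first breaks down when each $y_j$ occurs exactly twice. To see why this may be a real obstruction, evaluate Lie words in $\bR^3$ with the cross product, so that derivations become rotation invariant vector fields with integral coefficients. To cancel a divergence which is quadratic in each $y_j$, we need a field in the direction of some $y_j$ which is cubic in that variable. After contracting all the other variables, such a field becomes an integral multiple of $|Y|^2Y$, whose divergence is $5|Y|^2$. Thus, no cancellation is possible modulo $5$.

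\subsection{The general case}

Fix $r\geq 1$ and a prime $p=2s+3\geq 5$, and let $R=\bZ_{(p)}$ be the ring of rational numbers with denominator prime to $p$. Write $Y_1,\ldots,Y_r\in\bR^3$ for the coordinates on $(\bR^3)^r$, write $dY$ for the standard volume form, and let $\Delta_j$ be the Laplacian in the variable $Y_j$.

Let $\Omega^q$ denote the germs at the origin of real analytic $q$-forms on $(\bR^3)^r$ which are invariant under the diagonal action of $SO(3)$ and have all Taylor coefficients in $R$. These forms are closed under exterior product and exterior derivative.

\begin{definition}
For an analytic germ $Q$ at the origin of $(\bR^3)^r$, set
\[
\langle Q\rangle=(\Delta_1^s\cdots\Delta_r^sQ)(0).
\]
The \emph{residue} of a form $Q\,dY\in\Omega^{3r}$ is
\[
\res(Q\,dY)=\langle Q\rangle\bmod p\ \in R/pR=\bZ/p .
\]
\end{definition}

Note that $\langle Q\rangle$ is an integral linear combination of the Taylor coefficients of $Q$ of total degree $2sr=(p-3)r$.

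\begin{lemma}\label{lem:stokes}
$\res(d\eta)=0$, for every $\eta\in\Omega^{3r-1}$.
\end{lemma}

\begin{proof}
The form $\eta$ is the contraction of $dY$ with a vector field $(V_1,\ldots,V_r)$. Each $V_j$ is an $SO(3)$-equivariant germ $(\bR^3)^r\to\bR^3$ with coefficients in $R$, and
\[
d\eta=\sum_j(\dv_jV_j)\,dY,
\]
where $\dv_j$ is the divergence in the variable $Y_j$. By symmetry, it is enough to treat the term $j=r$.

Let $U(Y)$ be the homogeneous part of degree $2s+1$ of
\[
(\Delta_1^s\cdots\Delta_{r-1}^sV_r)(0,\ldots,0,Y),
\]
so that $\langle\dv_rV_r\rangle=\Delta^s\dv U$. Since Laplacians commute with rotations, $U$ is an equivariant polynomial map $\bR^3\to\bR^3$ with coefficients in $R$. The vector $U(e_1)$ is fixed by all rotations about the basis vector $e_1$, so $U(e_1)=\kappa e_1$ for some $\kappa\in R$. Equivariance and homogeneity now give $U(Y)=\kappa|Y|^{2s}Y$, and hence
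\[
\dv U=(2s+3)\,\kappa\,|Y|^{2s}=p\,\kappa\,|Y|^{2s}.
\]
Thus, $\langle\dv_rV_r\rangle\in pR$.
\end{proof}

We next exhibit a form with nonzero residue. Let $\ad Y$ denote the matrix of the map $v\mapsto 2Y\times v$, and put
\[
W=(\ad Y_1)^{2s}\cdots(\ad Y_r)^{2s}.
\]

\begin{lemma}\label{lem:nonzero}
The integer $\langle\tr W\rangle$ is prime to $p$.
\end{lemma}

\begin{proof}
The eigenvalues of $\ad Y$ are $0$ and $\pm 2\sqrt{-1}\,|Y|$, so
\[
\tr\big((\ad Y)^{2s}\big)=2(-4)^s|Y|^{2s}.
\]
From $\Delta|Y|^{2l}=2l(2l+1)|Y|^{2l-2}$, we obtain $\Delta^s|Y|^{2s}=(2s+1)!=(p-2)!$. The constant matrix $\Delta^s\big((\ad Y)^{2s}\big)$ commutes with $SO(3)$ and is therefore a scalar, which we find by taking the trace. As the factors of $W$ depend on distinct variables, it follows that
\begin{equation}\label{eq:value}
\langle\tr W\rangle=3\Big(\tfrac23\,(-4)^s\,(p-2)!\Big)^r .
\end{equation}
This is a unit in $R$.
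\end{proof}

\subsection{Word maps}

Identify $SO(3)$ with the group of nonzero quaternions modulo real scalars, and identify $\bR^3$ with the imaginary quaternions. We use the chart $Y\mapsto 1+Y$ near the identity. In this chart, the inverse of $Y$ is $-Y$, and the product of $Y$ and $Y'$ is
\[
\frac{Y+Y'+Y\times Y'}{1-Y\cdot Y'}.
\]
Each element $\mb u$ of the free group $F'$ on $\mb y_1,\ldots,\mb y_r$ thus defines a \emph{word map}, an analytic germ $((\bR^3)^r,0)\to(\bR^3,0)$ which we also denote by $\mb u$. It is $SO(3)$-equivariant and has integral Taylor coefficients.

The rotation $\Ad(Y):v\mapsto(1+Y)v(1+Y)^{-1}$ likewise has integral Taylor coefficients, and
\begin{equation}\label{eq:Ad}
\Ad(Y)=1+\ad Y+(\text{terms of degree at least }2).
\end{equation}
The assignment $\mb y_j\mapsto\Ad(Y_j)$ extends to a ring homomorphism $\Ad$ from $\bZ[F']$ to $3\times 3$ matrices of analytic germs.

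Let $\mu=(\mu^1,\mu^2,\mu^3)$ be the right invariant Maurer-Cartan form, i.e., the imaginary part of $dq\,q^{-1}$ for $q=1+Y$, and let $\omega=\mu^1\wedge\mu^2\wedge\mu^3$. Explicitly, $\mu$ sends a tangent vector $v$ at $Y$ to $(v+Y\times v)/(1+|Y|^2)$, and $\omega$ is $(1+|Y|^2)^{-2}$ times the standard volume form of $\bR^3$. For $\mb u,\mb v\in F'$, the product rule gives
\begin{equation}\label{eq:cocycle}
(\mb u\mb v)^*\mu=\mb u^*\mu+\Ad(\mb u)\,\mb v^*\mu,
\quad\text{and hence}\quad
\mb u^*\mu=\sum_j\Ad\Big(\frac{\partial\mb u}{\partial\mb y_j}\Big)\,\mb y_j^*\mu .
\end{equation}
Each $\mb u^*\omega$ is a closed form in $\Omega^3$. We write $\omega_j=\mb y_j^*\omega$ and
\[
\vol=\omega_1\wedge\cdots\wedge\omega_r=h\,dY,\qquad h=\prod_j(1+|Y_j|^2)^{-2}.
\]

The following is the Polyakov-Wiegmann identity. We include its proof in order to keep track of denominators.

\begin{lemma}\label{lem:PW}
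$(\mb u\mb v)^*\omega-\mb u^*\omega-\mb v^*\omega\in d\Omega^2$, for all $\mb u,\mb v\in F'$.
\end{lemma}

\begin{proof}
For $\bR^3$-valued $1$-forms $a,b,c$, define
\[
(a\times b)^l=\sum_{i,j}\epsilon_{ijl}\,a^i\wedge b^j
\qquad\text{and}\qquad
(a,b,c)=\sum_{i,j,l}\epsilon_{ijl}\,a^i\wedge b^j\wedge c^l ,
\]
where $\epsilon_{ijl}$ is the alternating symbol. Both expressions are symmetric in their arguments. We have $\omega=\frac16(\mu,\mu,\mu)$, and the Maurer-Cartan equation reads $d\mu=\mu\times\mu$.

Put $a=\mb u^*\mu$ and $b=\Ad(\mb u)\,\mb v^*\mu$. Since $\det\Ad(\mb u)=1$, we have $\frac16(b,b,b)=\mb v^*\omega$, and \eqref{eq:cocycle} gives
\[
(\mb u\mb v)^*\omega-\mb u^*\omega-\mb v^*\omega=\tfrac12\big((a,a,b)+(a,b,b)\big).
\]
Both $a$ and $a+b$ satisfy the Maurer-Cartan equation, so $da=a\times a$ and $db=2\,a\times b+b\times b$. The form $\beta=\sum_ia^i\wedge b^i$ lies in $\Omega^2$, and
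\[
d\beta=(a,a,b)-2(a,a,b)-(a,b,b)=-(a,a,b)-(a,b,b).
\]
The required primitive is thus $-\frac12\beta$, which lies in $\Omega^2$ since $p$ is odd.
\end{proof}

An endomorphism $\gamma$ of $F'$ defines a germ $\hat\gamma=(\gamma(\mb y_1),\ldots,\gamma(\mb y_r))$ from $(\bR^3)^r$ to itself. By \eqref{eq:cocycle},
\begin{equation}\label{eq:jacobian}
\hat\gamma^*\vol=D_\gamma\vol,\qquad\text{where}\quad
D_\gamma=\det\Big(\Ad\frac{\partial\gamma(\mb y_i)}{\partial\mb y_j}\Big)_{i,j}
\end{equation}
is the determinant of a $3r\times 3r$ matrix. Let $\det\gamma\in\bZ$ denote the determinant of the action of $\gamma$ on the abelianization of $F'$. The constant term of $D_\gamma$ is $(\det\gamma)^3$.

\begin{proposition}\label{prop:degree}
For every endomorphism $\gamma$ of $F'$,
\[
\res\big((D_\gamma-\det\gamma)\vol\big)=0.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:PW}, the assignment $\mb u\mapsto\mb u^*\omega$ is a homomorphism from $F'$ to the abelian group $\Omega^3/d\Omega^2$. If $e_{ij}$ is the exponent sum of $\mb y_j$ in $\gamma(\mb y_i)$, we therefore have
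\[
\gamma(\mb y_i)^*\omega\equiv\sum_je_{ij}\,\omega_j\quad\bmod d\Omega^2 .
\]
All of these forms are closed, so we may multiply the congruences for $i=1,\ldots,r$. Since the $\omega_j$ anticommute, the result is
\[
\hat\gamma^*\vol\equiv(\det\gamma)\vol\quad\bmod d\Omega^{3r-1}.
\]
Now apply \eqref{eq:jacobian} and Lemma~\ref{lem:stokes}.
\end{proof}

For automorphisms, one has the following familiar exact statement.

\begin{lemma}\label{lem:aut}
If $\gamma$ is an automorphism, then $D_\gamma$ is the constant $\det\gamma=\pm1$.
\end{lemma}

\begin{proof}
The assignment $\gamma\mapsto\hat\gamma$ reverses composition, so the automorphisms with $\hat\gamma^*\vol=\pm\vol$ form a subgroup of $\Aut(F')$. By \eqref{eq:jacobian}, this subgroup contains the permutations of the generators, the inversion $\mb y_1\mapsto\mb y_1^{-1}$, and (for $r\geq 2$) the transvection $\mb y_1\mapsto\mb y_1\mb y_2$. These generate $\Aut(F')$ by Nielsen's theorem \cite{MKS}. Thus $D_\gamma=\pm1$, and the sign is read off from the constant term.
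\end{proof}

\section{Obstructions to lifting}
\label{sect:obstruction}

We now return to $F$, with $1\leq m<n$ and $r=n-m$. Keep the prime $p=2s+3\geq 5$, and set $k=2sr=(p-3)r$. Define $\mb w\in\Gamma_{k+1}$ to be the iterated commutator
\[
\mb w=[\underbrace{\mb y_1,[\ldots,[\mb y_1}_{2s},[\ldots,[\underbrace{\mb y_r,[\ldots,[\mb y_r}_{2s},\mb x_1]\ldots],
\]
and consider the tuple
\[
(\mb u_1,\ldots,\mb u_m)=(\mb w\mb x_1,\mb x_2,\ldots,\mb x_m).
\]
Its image in $H$ is $(x_1,\ldots,x_m)$, so it is primitive in every $N_c$.

\begin{theorem}\label{thm:modp}
No primitive system in $F$ has the same image as $(\mb u_1,\ldots,\mb u_m)$ in the finite $p$-group $P_{k+1}$. In particular, this system does not lift from $N_c$ for any $c\geq(p-3)r+1$.
\end{theorem}

\begin{proof}
Suppose to the contrary that $\alpha\in\Aut(F)$ satisfies $\theta(\alpha(\mb x_i))\equiv_{k+1}\theta(\mb u_i)$, for $i\leq m$. By \eqref{eq:fox},
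\begin{equation}\label{eq:rows}
\theta\Big(\frac{\partial\alpha(\mb x_i)}{\partial\mb x_j}\Big)\equiv_k\frac{\partial\,\theta(\mb u_i)}{\partial x_j},
\qquad\text{for } i\leq m \text{ and all } j.
\end{equation}
Let $\pi:F\to F'$ be the retraction which kills $\mb x_1,\ldots,\mb x_m$. Define the endomorphism $\gamma$ of $F'$ by $\gamma(\mb y_j)=\pi\alpha(\mb y_j)$, and form the $3n\times 3n$ matrix
\[
M=\Big(\Ad\,\pi\,\frac{\partial\alpha(\mb x_i)}{\partial\mb x_j}\Big)_{1\leq i,j\leq n}
\]
of integral power series in $Y_1,\ldots,Y_r$. Put $\varepsilon=\det\alpha=\pm1$. Applying Lemma~\ref{lem:aut} in rank $n$ and setting the first $m$ vector variables equal to zero, we find
\begin{equation}\label{eq:detM}
\det M=\varepsilon .
\end{equation}

We next compute this determinant in a second way. The homomorphism $\Ad\circ\pi$ is $\theta$ followed by the substitution $x_i\mapsto 0$, for $i\leq m$, and $y_j\mapsto\Ad(Y_j)-1$. This substitution respects the relation $\equiv_k$. By \eqref{eq:rows}, we may thus use the $\mb u_i$ to compute the first $m$ block rows of $M$ up to $\equiv_k$.

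For $2\leq i\leq m$, we obtain the corresponding rows of the identity matrix. For $i=1$, we have
\[
\theta(\mb u_1)=1+x_1+w+(\text{terms of degree at least }k+2),
\]
where $w\in\El_{k+1}$ is the class of $\mb w$. Every monomial of $w$ contains $x_1$ exactly once, and the only one ending in $x_1$ is $y_1^{2s}\cdots y_r^{2s}x_1$, with coefficient one. The derivatives of the other monomials of $w$ are killed by the substitution. In view of \eqref{eq:Ad}, the first block row is therefore $(1+W,0,\ldots,0)$ up to $\equiv_k$.

Finally, $\pi$ commutes with each $\partial/\partial\mb y_j$, so the lower right $3r\times 3r$ block of $M$ is the matrix whose determinant is $D_\gamma$. Since $W$ is homogeneous of degree $k$, \eqref{eq:detM} gives $\varepsilon\equiv_k(1+\tr W)D_\gamma$, that is,
\[
D_\gamma\equiv_k\varepsilon\,(1-\tr W).
\]

The constant terms of \eqref{eq:rows} show that the matrix of $\alpha$ on $H/pH$ is block triangular, with diagonal blocks the identity and the matrix of $\gamma$. Thus, $\det\gamma\equiv\varepsilon$ modulo $p$. Since $h$ has constant term one, we conclude that
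\[
(D_\gamma-\det\gamma)\,h\equiv_k-\varepsilon\tr W .
\]
The residue depends only on the coefficients of degree $k$ modulo $p$, so Proposition~\ref{prop:degree} implies that $p$ divides $\langle\tr W\rangle$. This contradicts Lemma~\ref{lem:nonzero}.

The last assertion follows since $P_{k+1}$ is a quotient of $N_c$ for $c\geq k+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Proposition~\ref{prop:lifts} gives the lifts in the stated range. If $m<n$ and $c\geq 2(n-m)+1$, then Theorem~\ref{thm:modp} with $p=5$ gives a system which does not lift. If $m=n$ and $c\geq 3$, take such a system of $n-1$ elements and complete it to a basis of $N_c$. This basis cannot lift either.
\end{proof}

\subsection{Finite and profinite quotients}

Two generating $n$-tuples of a group are \emph{Nielsen equivalent} if the corresponding epimorphisms from $F$ differ by an automorphism of $F$.

\begin{corollary}\label{cor:nielsen}
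For each $n\geq 2$ and each prime $p\geq 5$, there are a finite $p$-group and two generating tuples $(g_1,g_2,\ldots,g_n)$ and $(g_1',g_2,\ldots,g_n)$ such that $g_1'$ is not an entry of any tuple Nielsen equivalent to the first.
\end{corollary}

\begin{proof}
Take $m=1$ in Theorem~\ref{thm:modp}, and let $g_i$ and $g_1'$ be the images in $P_{k+1}$ of $\mb x_i$ and $\mb w\mb x_1$. The entries of the tuples Nielsen equivalent to $(g_1,\ldots,g_n)$ are exactly the images of the primitive elements of $F$.
\end{proof}

Puder-Parzanchevski \cite{PP} proved that an element of $F$ which is primitive in the profinite completion is already primitive in $F$. In the other direction, we have:

\begin{corollary}\label{cor:dense}
Let $\widehat F$ be the profinite completion of $F$, or its pro-$p$ completion for a prime $p\geq 5$. The primitive elements of $F$ are not dense in the set of primitive elements of $\widehat F$.
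\end{corollary}

\begin{proof}
In the profinite case, choose any prime $p\geq 5$. By Gasch\"utz's lemma \cite[Proposition 2.5.4]{RZ}, a generating $n$-tuple of a finite quotient of an $n$-generated profinite group lifts to a generating $n$-tuple. Lift the tuple $(g_1',g_2,\ldots,g_n)$ of Corollary~\ref{cor:nielsen} to $\widehat F$ in this way. The lift is a basis, since $\widehat F$ is Hopfian. The preimage of $g_1'$ is thus an open subset of $\widehat F$ which contains a primitive element of $\widehat F$ but none of $F$.
\end{proof}

\section{Examples in rank three}
\label{sect:examples}

We close by writing out the case $n=3$ and $m=1$, where the threshold is $c=4$. Denote the generators by $\mb x=\mb x_1$, $\mb a=\mb y_1$, and $\mb b=\mb y_2$.

\subsection{A lift in class four}

Consider the automorphisms
\[
\sigma:\mb x\mapsto[\mb a,\mb b]\,\mb x,\qquad
\kappa_1:\mb b\mapsto\mb a\mb b\mb a^{-1},\qquad
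\kappa_2:\mb b\mapsto\mb x\mb b\mb x^{-1},
\]
each of which fixes the generators not shown. Their images under $\tau_1$ are $[a,b]\partial_1$, $D_1=[a,b]\partial_3$, and $D_2=[x,b]\partial_3$. For $\alpha=[\kappa_2,[\kappa_1,\sigma]]$, we find as in the proof of Lemma~\ref{lem:span} that
\[
\tau_3(\alpha)(x)=D_2D_1[a,b]=[a,[a,[x,b]]].
\]
Thus, $\alpha(\mb x)$ is a lift of the primitive element $[\mb a,[\mb a,[\mb x,\mb b]]]\,\mb x$ of $N_4$. This case lies just outside the range $c\leq n-m+1$ of \cite{GG}.

\subsection{The obstruction in class five}

Take $p=5$, so $\mb w=[\mb a,[\mb a,[\mb b,[\mb b,\mb x]]]]$. For a word in $a$ and $b$, let $\phi$ be the value of $\langle\tr(\,\cdot\,)\rangle$ after the substitution $a\mapsto\ad Y_1$, $b\mapsto\ad Y_2$. Up to cyclic permutation, there are two words in which each letter occurs twice. Their values are
\[
\phi(aabb)=768\qquad\text{and}\qquad\phi(abab)=384,
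\]
the first being an instance of \eqref{eq:value}.

The trace to be cancelled is $\partial w/\partial x=aabb$. One might try to cancel it by also moving $\mb a$, say by
\[
f_1=[a,[a,[b,[b,a]]]]\qquad\text{or}\qquad f_2=[b,[a,[a,[a,b]]]].
\]
Modulo cyclic permutations, one computes
\[
\frac{\partial f_1}{\partial a}=-aabb+2\,abab
\qquad\text{and}\qquad
\frac{\partial f_2}{\partial a}=-4\,aabb+3\,abab .
\]
On these, $\phi$ takes the values $0$ and $-1920$, both divisible by $5$ in accordance with Lemma~\ref{lem:stokes}. The two expressions span a subgroup of index five which does not contain $aabb$. The trace can therefore be cancelled over the rationals but not over the integers, and Theorem~\ref{thm:modp} shows that no choice at all of images for $\mb a$ and $\mb b$ avoids this obstruction.

\end{document}
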